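\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\Esix}{\mathsf{E}_6}
\newcommand{\Esev}{\mathsf{E}_7}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\EP}{f_{\mathrm{EP}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
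\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Algebraic modular forms on $\Esix$ and Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross conjectured that the Hecke eigenvalues of automorphic forms on a reductive group which is compact at infinity come from Galois representations with values in the $L$-group. We construct these representations for the adjoint groups of type $\Esix$ over a totally real field, for every weight, level and prime $\ell$. They match the Satake parameters at all but finitely many places, including places where the group is not split. The construction passes through an endoscopic transfer to $\Esev$ and the cohomology of the exceptional Shimura variety of dimension $27$.
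\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Eichler and Shimura found that the Hecke correspondence $T_p$ on a modular curve reduces modulo $p$ to the sum of Frobenius and its transpose. In the hands of Deligne, this congruence produced a two-dimensional Galois representation for each holomorphic eigenform of weight at least two. Many of the same eigenvalues occur in a more elementary setting, namely in functions on the ideal classes of a definite quaternion algebra.

The elementary setting exists for groups of every type. Let $F$ be a totally real field, and call a reductive group $H$ over $F$ \emph{definite} if $H(F\otimes\R)$ is compact. Automorphic forms of given weight and level on $H$ are then functions on a finite set; they are the algebraic modular forms of Gross. An automorphic representation $\pi$ has a Satake parameter $c_w(\pi)$ in the $L$-group of $H$ at almost every place $w$. Gross conjectured in \cite{Gr1,Gr2} that these parameters, suitably normalized, are the Frobenius classes of a Galois representation. Buzzard and Gee \cite{BG} gave a formulation for all reductive groups.

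For unitary groups this is the subject of a long series of works, among them \cite{HT} and \cite{CH}. Kret and Shin \cite{KS1,KS2} treat symplectic and even orthogonal similitude groups under a Steinberg hypothesis, and Gross and Savin \cite{GS} approach $\mathsf{G}_2$ by a theta lift to $\mathrm{PGSp}_6$. All these constructions lead back to Shimura varieties of abelian type. The Shimura varieties of types $\Esix$ and $\Esev$ are not of abelian type, and we know of no published construction for general forms on these groups.

A definite group of type $\Esix$ becomes an inner form over a CM extension $E/F$. If it is adjoint, its $L$-group is ${}^LH=\hat H\rtimes\Gal(E/F)$ with $\hat H$ simply connected. Fix a prime $\ell$ and an isomorphism $\C\cong\Ql$. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $H$ be a definite adjoint group of type $\Esix$ over $F$, and let $\pi$ be an automorphic representation of $H(\A_F)$. There is a continuous homomorphism
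$$
\rho:\Gal(\bar F/F)\to{}^LH(\Ql),
$$
compatible with the projections to $\Gal(E/F)$, such that for all but finitely many places $w$, $\rho$ is unramified at $w$ and the semisimple part of $\rho(\Frob_w)$ is $\hat H$-conjugate to $c_w(\pi)$.
\end{thm}

The analogous statement for forms (mod $\ell$) follows; see Corollary~\ref{cor:modl}.

The places inert in $E$ are the main obstacle. A Shimura variety of type $\Esix$ should give a $27$-dimensional representation of $\Gal(\bar F/E)$. At an inert place this sees only $c_w(\pi)^2$, and squaring is generically four-to-one on semisimple classes in the non-identity component of ${}^LH$. We therefore embed ${}^LH$ in a connected group of type $\Esev$, where the four classes remain distinct.

The proof has two parts. In \S\ref{sec:E7} we construct Galois representations for definite groups of type $\Esev$. We show that forms which are Steinberg at a place above $\ell$, and otherwise generic, are Zariski dense in the $\ell$-adic Hecke algebra. For these forms, a congruence relation and the Hodge--Tate weights force the Galois action on cohomology to factor through the dual group. No points are counted. In \S\ref{sec:E6} we transfer a dense set of forms from $\Esix$ to $\Esev$, after twisting by a character of large infinity type, and show that the resulting representations come from ${}^LH$.

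Several ideas are borrowed. The proof of the congruence relation follows the plan of B\"ultel \cite{Bu} and Wedhorn \cite{We}. The use of such a relation to control a monodromy group is in the spirit of Nekov\'a\v{r} \cite{Ne}. Lemma~\ref{lem:iwasawa} is an averaged version of an estimate proved by Fu \cite{Fu} for products of $\mathrm{SL}_2$. Congruences to forms with prescribed behaviour at $\ell$ were used to remove local hypotheses by Fintzen and Shin \cite{FS}. We rely on the recent preprints of Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY} for integral models.

The conjectures also prescribe $\rho$ at the ramified places, above $\ell$ and at infinity. We do not prove these refinements, and our finite set of excluded places is not explicit.

\section{Groups of type $\Esev$}\label{sec:E7}

\subsection{Algebraic modular forms}

Fix a place $v$ of $F$ above $\ell$. For each finite place $w$, fix an embedding $\bar F\to\bar F_w$ and a geometric Frobenius $\Frob_w$, and let $q_w$ be the size of the residue field. The letter $S$ denotes a finite set of places consisting of the infinite places and all places above some set of primes containing $2$ and $\ell$.

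Let $\hat G$ be the split simply connected group of type $\Esev$, with maximal torus $\hat T$ and Weyl group $W$. Let $V$ be its representation of dimension $56$. The set $\Omega$ of weights of $V$ is a single $W$-orbit, and $\Omega=-\Omega$. Put
$$
\hat G^+=\Gm\cdot\hat G\subset\GL(V),\qquad T^+=\Gm\cdot\hat T.
$$
For an adjoint group of type $\Esev$, we let $c_w(\pi)\in\hat G^+$ be $q_w^{27/2}$ times the unitarily normalized Satake parameter.

In \S\ref{sec:red} and \S\ref{sec:density} the two types are treated together. We write $\mathbf G$ for a definite adjoint group of type $\Esev$ or $\Esix$, and $\cL$ for $\hat G^+$ or ${}^LH$ respectively. Let $r$ be the faithful representation of $\cL$ given by $V$ in the first case, and induced from a $27$-dimensional representation of $\hat H$ in the second. The parameter $c_w(\pi)$ lies in a coset $\cL_w$ of the dual group which is defined over $\Q$. The Satake isomorphism identifies the spherical Hecke algebra $\cH_w$ over $\Q$ with the ring of invariant functions on $\cL_w$, and $\tr r$ corresponds to a Hecke operator with coefficients in $\Z[1/q_w]$.

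Write $x\sim y$ if the semisimple parts of $x$ and $y$ are conjugate under $\cL^\circ$. Homomorphisms $\rho:\Gal(\bar F/F)\to\cL(\Ql)$ are always continuous, and compatible with the maps to $\Gal(E/F)$ in type $\Esix$. We say that $\rho$ is \emph{attached to $\pi$ outside $S$} if it is unramified outside $S$ and $\rho(\Frob_w)\sim c_w(\pi)$ for all $w\notin S$.

Let $K^\ell$ be a compact open subgroup of $\mathbf G(\A_F^{\infty,\ell})$, hyperspecial outside $S$, and put
$$
X=\mathbf G(F)\backslash\mathbf G(\A_F^\infty)/K^\ell,\qquad \mathcal G=\mathbf G(F\otimes\Q_\ell).
$$
Let $\T$ be the completion of the spherical Hecke algebra outside $S$ acting on $C(X,\Z_\ell)$. It is a profinite $\Z_\ell$-algebra without $\ell$-torsion. Let $L/\Q_\ell$ be a finite extension splitting $\mathrm{Res}_{F/\Q}\mathbf G$, and let $V_\lambda$ be the irreducible algebraic representation over $L$ of highest weight $\lambda$. For $J\subset\mathcal G$ compact open, $\Hom_J(V_\lambda,C(X,L))$ is the space of algebraic modular forms of weight $\lambda$ and level $K^\ell J$. Thus each automorphic representation $\pi$ with $\pi^{K^\ell}\neq0$ defines a continuous character $t\mapsto t(\pi)$ of $\T$.

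\subsection{Main result and reductions}\label{sec:red}

This section is devoted to the proof of

\begin{thm}\label{thm:E7}
Let $G$ be a definite adjoint group of type $\Esev$ over $F$. There is a finite set $S_0$, depending only on $G$ and $\ell$, with the following property. If $S\supset S_0$ and $\pi$ is an automorphic representation of $G(\A_F)$ which is spherical outside $S$, then some $\rho:\Gal(\bar F/F)\to\hat G^+(\Ql)$ with $r\circ\rho$ semisimple is attached to $\pi$ outside $S$.
\end{thm}

Fix a finite union $Y$ of affine hyperplanes in the space of weights, containing the walls. Fix also a nonzero element $h$ of $\C\otimes\bigotimes_{w\notin S}\cH_w$. Let $\Pi(Y,h)$ be the set of automorphic representations $\pi$ of $\mathbf G$ such that $\pi^{K^\ell}\ne0$, $\pi_v$ is the Steinberg representation, the weight is not in $Y$, and $h(\pi)\neq0$.

\begin{prop}\label{prop:dense}
An element of $\T$ which vanishes on $\Pi(Y,h)$ is zero.
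\end{prop}

We prove this in \S\ref{sec:density}. It is used as follows.

\begin{prop}\label{prop:interp}
Suppose given $0\neq h_w\in\cH_w$ for each $w\notin S$. Suppose that for each $\pi\in\Pi(Y,h)$ there is $\rho_\pi:\Gal(\bar F/F)\to\cL(\Ql)$, unramified outside $S$, such that
\begin{enumerate}
\item $\tr r\rho_\pi(\Frob_w)=\tr r(c_w(\pi))$ for a set of places $w$ of density one;
\item $\rho_\pi(\Frob_w)\sim c_w(\pi)$ whenever $h_w(\pi)\neq0$.
\end{enumerate}
Then every automorphic representation $\pi_0$ with $\pi_0^{K^\ell}\neq0$ has a homomorphism $\rho$ attached to it outside $S$, with $r\circ\rho$ semisimple.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:dense} the compact ring $\T$ is a closed subring of $\prod_{\pi\in\Pi(Y,h)}\Ql$. Consider the function $g\mapsto(\tr r\rho_\pi(g))_\pi$. By (1) and Chebotarev's theorem, its projection to any finite set of factors takes values in the image of $\T$. It is therefore a continuous pseudocharacter with values in $\T$. By \cite{Ta}, its specialization at $\pi_0$ is the trace of a continuous semisimple representation $R$, of dimension $N=\dim r$ and unramified outside $S$.

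The image of $R$ is a compact $\ell$-adic Lie group. Choose $g_1,\dots,g_m\in\Gal(\bar F/F)$ which generate it topologically; in type $\Esix$, do this for the image in $\GL_N\times\Gal(E/F)$. Let $Q$ be a finite set of places outside $S$, and append the $\Frob_w$, $w\in Q$, to obtain a tuple of length $m'$. Let $Z\subset\cL^{m'}$ be the product of the components corresponding to the $g_i$ and of the $\cL_w$. The map
$$
Z/\!/\cL^\circ\to\GL_N^{m'}/\!/\GL_N
$$
is finite (\cite{Vi}, and \cite{Ma} for disconnected groups). Hence the image of $Z$ in
$$
(\GL_N^{m'}/\!/\GL_N)\times\prod_{w\in Q}\cL_w/\!/\cL^\circ
$$
is closed. Its equations are polynomials in traces of words and in elements of the $\cH_w$, so they can be evaluated in $\T[1/\ell]$. By (2) the values vanish on $\Pi(Y,h\prod_{w\in Q}h_w)$. They are therefore zero, and in particular they vanish at $\pi_0$.

We obtain a point of $Z$ with closed orbit, having the same invariants in $\GL_N$ as the image of our tuple under $R$, and having the class $c_w(\pi_0)$ at each $w\in Q$. Both tuples are semisimple, so they are conjugate in $\GL_N$. Thus a conjugate of $R$ is of the form $r\circ\rho_Q$, with $\rho_Q(\Frob_w)\sim c_w(\pi_0)$ for $w\in Q$.

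The homomorphism $\rho_Q$ is determined by $(\rho_Q(g_i))_i$. This tuple has a closed orbit, which lies in a fixed fibre of the finite map for $Q=\emptyset$. So the $\rho_Q$ fall into finitely many $\cL^\circ$-conjugacy classes, and one class works for all $Q$.
\end{proof}

\subsection{Density of Steinberg forms}\label{sec:density}

Let $D=\dim\mathcal G$ and put
$$
P_k=\bigoplus_{|\lambda|\le k}\End(V_\lambda),\qquad p_k=\dim P_k,
$$
with $\mathcal G$ acting by left multiplication. By Weyl's dimension formula $p_k\asymp k^D$, and the weights in $Y$ contribute $O(k^{D-1})$.

For $J\subset\mathcal G$ compact open, let $\Lambda(J)=\Z_\ell[[J]]$. For a finitely generated $\Lambda(J)$-module $M$, let $\rk M$ be $\vol(J_0)$ times the rank of $M$ over the domain $\Lambda(J_0)$, where $J_0\subset J$ is any uniform open subgroup.

\begin{lem}\label{lem:iwasawa}
As $k\to\infty$, we have $\dim_L(M\otimes P_k)_J=(\rk M/\vol J+o(1))\,p_k$.
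\end{lem}

\begin{proof}
Suppose first that $\rk M=0$; we may then shrink $J$. The group $\mathbf G$ is isotropic at every finite place, so $\Lie\mathcal G$ has a basis of nilpotent elements. Scaling this basis, we may assume that $J$ is uniform with unipotent generators $g_1,\dots,g_D$, and that the graded ring of $\mathbb F_\ell[[J]]$ is the polynomial ring in the symbols of $b_i=g_i-1$.

It is enough to treat a cyclic module defined by one element $a\notin\ell\Lambda(J)$, that is, to bound $\dim P_k/aP_k$. The image of $\cO_L[[J]]$ in $P_k$ is a lattice, on which $b_i^{Ck}=0$ for a constant $C$. Reduce modulo the maximal ideal of $\cO_L$ and pass to graded modules. This gives
$$
\dim P_k/aP_k\le\dim\mathbb F_\ell[b_1,\dots,b_D]/(\operatorname{gr}a,b_1^{Ck},\dots,b_D^{Ck})=O(k^{D-1}).
$$

In general, take $J_0$ normal in $J$, of index $e$. Since $\mathbf G$ is adjoint, $J$ has no nontrivial finite normal subgroup. So $\mathbb F_\ell[[J]]$ is a prime ring \cite{AB}, and hence so is $\Lambda(J)$. Inverting the nonzero elements of $\Lambda(J_0)$ thus gives a simple artinian ring. Over this ring $M^e$ becomes free, say of rank $j$. Clearing denominators, we get maps in both directions between $M^e$ and $\Lambda(J)^j$ whose cokernels have rank zero. The lemma follows from the first case and right exactness.
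\end{proof}

We recall the Euler--Poincar\'e function of an adjoint simple group over $F_v$ from \cite[\S2]{Ko2}:
$$
\EP=\sum_\sigma(-1)^{\dim\sigma}\vol(J_\sigma)^{-1}\operatorname{sgn}_\sigma.
$$
Here $\sigma$ runs over the facets of the building up to conjugacy, $J_\sigma$ is the stabilizer, and $\operatorname{sgn}_\sigma$ is its orientation character. We have $\EP(1)\neq0$. The trace of $\EP$ on an irreducible unitary representation is $1$ for the trivial representation, $\pm1$ for the Steinberg representation, and $0$ otherwise. For suitable measures, its strongly regular orbital integrals are $1$ at elliptic elements and $0$ elsewhere.

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $0\neq t\in\T$ and let $M$ be the dual of $C(X,\Z_\ell)$. It is finite free over $\Lambda(J_0)$, so $\rk tM>0$. Fix a level $J^v$ at the other places above $\ell$. Apply Lemma~\ref{lem:iwasawa} to $M$ and $M/tM$, twisted by $\operatorname{sgn}_\sigma$, with $J=J_\sigma J^v$. The difference computes the rank of $t$ on algebraic modular forms. Taking the alternating sum over $\sigma$, we find
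$$
\sum_{|\lambda|\le k}\dim V_\lambda\sum_{\substack{\pi\text{ of weight }\lambda\\ t(\pi)\ne0}}m(\pi)\dim(\pi^{\infty,v})^{K^\ell J^v}\tr\pi_v(\EP)
=\Bigl(\frac{\EP(1)\rk tM}{\vol J^v}+o(1)\Bigr)p_k.
$$
If $\pi_v$ is trivial then $\lambda=0$, by strong approximation. Count forms of Iwahori level at $v$ and weight $|\lambda|\le k$, each with multiplicity $\dim V_\lambda$. We have shown that those which are Steinberg at $v$ and satisfy $t(\pi)\neq0$ number at least a positive constant times $p_k$. Those with $\lambda\in Y$ number $o(p_k)$.

It remains to see that those with $h(\pi)=0$ number $o(p_k)$. For a Hecke operator $h'$, the trace formula expresses the trace of $h'$ in weight $\lambda$ as a fixed finite linear combination of values $\tr V_\lambda(\gamma)$. For $\gamma\neq1$, Weyl's character formula gives
$$
\sum_{|\lambda|\le k}\dim V_\lambda\cdot\tr V_\lambda(\gamma)=O(k^{D-1})
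$$
(see \cite[\S1]{CC}). So the weighted trace of $h'$, divided by $p_k$, tends to a constant times $h'(1)$. Apply this to the powers of $h^*h$. The spectral measures of $h^*h$ then converge weakly to a multiple of the image of the spherical Plancherel measure. The latter is absolutely continuous on a compact torus, so the limit has no atom at $0$.
\end{proof}

\subsection{The simple trace formula}

We shall use the following known result. Transfers of test functions exist, and the fundamental lemma holds for the whole spherical Hecke algebra, by \cite{Wa,Ng,Ha}.

\begin{thm}[{\cite{Ar1,Ko1,Ko2,La}; see \cite[\S6]{KS1}}]\label{thm:stf}
Consider a connected reductive group over $F$ whose adjoint group is absolutely simple and whose centre is compact at infinity. Let $f=\bigotimes f_u$ be a test function such that $f_v$ is the pullback of $\EP$ times a test function on the maximal torus quotient. Assume that the group is definite, or that $f_\infty$ is a pseudocoefficient of a discrete series representation of regular highest weight. Then the trace of $f$ on the discrete spectrum equals $ST_e(f^*)$. Here $f^*$ is a transfer of $f$ to the quasi-split inner form, and $ST_e$ is the elliptic part of the stable trace formula of that form.
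\end{thm}

Now let $G$ be as in Theorem~\ref{thm:E7} and choose a real place $\infty_1$. By \cite[\S2]{Ko1} there is an inner form $G'$ of $G$ which is the noncompact Hermitian form at $\infty_1$ and is isomorphic to $G$ away from $\infty_1$ and $v$.

\begin{cor}\label{cor:JL}
Let $\pi\in\Pi(Y,h)$. For every discrete series representation $\tau$ of $G'(F\otimes\R)$ with the infinitesimal character of $\pi_\infty$, there is a cuspidal representation $\pi'$ of $G'(\A_F)$ with $\pi'_\infty\cong\tau$ and $\pi'_w\cong\pi_w$ for $w\notin S$.
\end{cor}

\begin{proof}
On $G$ and $G'$, take $\EP$ at $v$, pseudocoefficients of $\pi_\infty$ and $\tau$ at infinity, and the same functions elsewhere. Their stable orbital integrals are proportional, so the two traces are proportional. At the remaining places of $S$, use the characteristic function of a small compact open subgroup. All representations of $G$ with the spherical eigenvalues of $\pi$ then contribute with the same sign. Hence these eigenvalues occur for $G'$, in a discrete representation $\pi'$ on which the pseudocoefficient has nonzero trace. Since the weight is regular, $\pi'_\infty\cong\tau$, and so $\pi'$ is cuspidal.
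\end{proof}

\subsection{The congruence relation}

The group $\mathrm{Res}_{F/\Q}G'$ defines Shimura varieties $\Sh_K$ of dimension $27$ with reflex field $F$. Let $\mu$ be the Hodge cocharacter and $\delta$ the half sum of the positive roots. We take $K$ inside a fixed neat level $K_0$.

By \cite[Theorems 1.3 and 1.5, \S1.3, \S2]{BST} and \cite{MY}, together with spreading out, there is a finite set $S_0$ with the following properties. Let $w\notin S_0$ have residue characteristic $p$ and residue field $k$, and let $K$ be hyperspecial at $p$.
\begin{itemize}
\item[(M1)] $\Sh_K$ has a smooth model $\cS_K$ over $\cO_w$ with ample canonical bundle, and the transition maps away from $p$ are finite \'etale. The scheme $\cS_{K_0}$ has a smooth compactification whose boundary has relative normal crossings. A point over a finite extension of $F_w$ is integral if and only if its $\ell$-adic Galois representation is unramified.
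\item[(M2)] The $p$-adic local system comes from a formally \'etale map from the completion of $\cS_K$ to the stack of apertures of \cite{GM}.
\item[(M3)] The $\mu$-ordinary locus is open and dense in the special fibre, and each of its closed points lifts to a special point.
\end{itemize}

We use (M2) through the following consequences. The geometric points of the special fibre carry $F$-crystals with group structure, of type $\mu$. The isocrystal at a closed point is obtained by applying $D_{\mathrm{cris}}$ to the $p$-adic Galois representation of any lift. The maps to the stacks of truncated apertures are smooth, and modulo $p$ these stacks have the same perfection as the stacks of truncated Witt vector displays. Finally, the canonical bundle of the special fibre is pulled back from the stack of zips.

Write $\cS=\cS_K$, and let $\cS^b\subset\cS_{\bar k}$ be the Newton stratum of an isocrystal $b$ with Newton point $\nu_b$. By \cite[\S3]{Zh}, the affine Deligne--Lusztig variety $X_\mu(b)$ has dimension
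$$
e_b=\langle\delta,\mu-\nu_b\rangle-\tfrac12\operatorname{def}(b),
$$
where $\operatorname{def}(b)$ is the defect. If the defect is zero, $b$ is represented by a cocharacter of the split group $G'_{F_w}$ bounded by $\mu$. As $\mu$ is minuscule, $b$ is then $\mu$-ordinary. In that case $e_b=0$.

\begin{lem}\label{lem:newton}
We have $\dim\cS^b\le\langle2\delta,\nu_b\rangle+e_b$, and every complete subvariety of $\cS^b$ has dimension at most $e_b$.
\end{lem}

\begin{proof}
By \cite[Theorem 2.23]{He}, the class of $b$ meets the hyperspecial double coset of type $\mu$ in a subset defined at a finite level of truncation, of codimension $27-\langle2\delta,\nu_b\rangle-e_b$. The first assertion follows from the smoothness of the maps to the truncated stacks.

Let $Z\subset\cS^b$ be complete and irreducible, of dimension greater than $e_b$. The crystal at its geometric generic point is given by a point of $X_\mu(b)$. It is therefore defined over an algebraically closed subfield $\kappa$ of transcendence degree at most $e_b$. The closure $Z'$ of this geometric point in $Z_\kappa$ is complete of positive dimension, and its generic point lies in a central leaf defined over $\kappa$.

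Central leaves are closed in Newton strata (this is Oort's theorem; see \cite[\S2]{HK} for crystals with group structure). So $Z'$ lies in one leaf, and hence in one zip stratum. The reduced automorphism group of a zip has unipotent identity component \cite{PWZ}, so the canonical bundle is torsion on $Z'$. This contradicts ampleness.
\end{proof}

Let $P_w(X)\in\cH_w[X]$ be the characteristic polynomial of $c_w$ on $V$.

\begin{thm}\label{thm:ES}
For every algebraic $\ell$-adic coefficient system $\mathbb V$, the Galois representation $H^{27}(\Sh_{K,\bar F},\mathbb V)$ is unramified at $w$, and $P_w(\Frob_w)$ acts nilpotently on it.
\end{thm}

\begin{proof}
By (M1) the cohomology is unramified and agrees with that of the special fibre.

Let $C\subset\cS\times\cS$ be the closure of a Hecke correspondence at $w$. The two coordinates of a point of its generic fibre have isomorphic $\ell$-adic and rational $p$-adic Galois representations. By (M1), both projections of $C$ are proper. By (M2), $C_{\bar k}$ lies in $\bigcup_b\cS^b\times\cS^b$. By Lemma~\ref{lem:newton}, its part above $\cS^b$ has dimension at most
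$$
\langle2\delta,\nu_b\rangle+2e_b=27-\operatorname{def}(b),
$$
and $C$ is finite above the $\mu$-ordinary locus. Since $C_{\bar k}$ has pure dimension $27$, each of its components dominates a component of the first factor.

Write $P_w(X)=\sum T_iX^i$. Let $[T_i]$ be the specialization of the cycle $T_i$, and let $\Fr$ be the $q_w$-power Frobenius. We claim that
\begin{equation}\label{eq:cycle}
\sum_i(1\times\Fr^i)_*[T_i]=0.
\end{equation}
By the previous paragraph, it suffices to check the fibre of this cycle over each $\mu$-ordinary closed point $\bar x$. The fibre of $[T_i]$ is the reduction of the zero-cycle $T_ix$, for any lift $x$ of $\bar x$. By (M3) we can take $x=[y,a]$ special, with cocharacter $\mu_y$.

The Newton cocharacter of $\bar x$, viewed in $G'_{F_w}$, is the average of the conjugates of $\mu_y$ under $\Gal(\bar F_w/F_w)$. It has the same length as $\mu_y$ because $\bar x$ is $\mu$-ordinary. So $\mu_y$ is defined over $F_w$. For $g\in G'(F_w)/K_w$, let $R(g)$ be the reduction of $[y,ga^w]$. The reciprocity law of the canonical model gives
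\begin{equation}\label{eq:recip}
R(\tau g)=\Fr R(g),\qquad\tau=\mu_y(p)^{\pm1}.
\end{equation}

The Hodge--Tate filtration at $x$ is given by one of the two parabolic subgroups defined by $\mu_y$. Let $N\subset G'_{F_w}$ be its unipotent radical. We show that $R$ is invariant under $N(F_w)$.

Let $\Gamma$ be the geometric monodromy group of the $p$-adic local system on the residue polydisc of $\bar x$. Two points in one $\Gamma$-orbit lie on the same connected component of a Hecke correspondence above this polydisc. The second projection of that component reduces into a finite set, hence to one point. So $R$ is $\Gamma$-invariant.

The geometric Sen operator is functorial in the structure group \cite{RC1}, so on the polydisc it takes values in $\Lie\Gamma\otimes\C_p$. On a Shimura variety its image is the nilradical of the Hodge--Tate parabolic \cite[\S4]{RC2}. Hence $\Gamma$ contains an open subgroup of $N(F_w)$. By \eqref{eq:recip}, the group of left translations preserving $R$ is normalized by $\tau$. It therefore contains all of $N(F_w)$.

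Now $\cH_w$ acts on $\Q[N(F_w)\backslash G'(F_w)/K_w]$ through the constant term map to the Hecke algebra of the Levi quotient. Translation by $\tau$ is an element of the latter algebra. Its Satake transform is $q_w^{27\epsilon/2}\omega$ for some $\omega\in\Omega$. The sign $\epsilon$ records whether $\tau$ contracts $N$, and does not depend on $x$. This proves \eqref{eq:cycle} with $q_w^{27\epsilon/2}$ in place of $q_w^{27/2}$. On the trivial representation in $H^{54}_c$, Frobenius acts by $q_w^{27}$ and the unitary Satake eigenvalues are at most $q_w^{27/2}$. Hence $\epsilon=1$.

It follows that $P_w(\Frob_w)$ kills $H^*(\Sh_{K,\bar F},\Z/\ell^n)$, for all $n$ and all levels at $\ell$. Apply the Hochschild--Serre spectral sequence to covers trivializing a lattice in $\mathbb V$ modulo $\ell^n$. It shows that $P_w(\Frob_w)^{28}$ kills $H^{27}(\Sh_{K,\bar F},\mathbb V)$.
\end{proof}

\subsection{Construction of the Galois representation}

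View $T^+$ inside the diagonal torus $\Gm^\Omega$. A \emph{relation} is a character $(a_\omega)\in\Z^\Omega$ of $\Gm^\Omega$. It is \emph{valid} if it is trivial on $T^+$, that is, if $\sum a_\omega=0$ and $\sum a_\omega\omega=0$. It is \emph{short} if $\sum|a_\omega|\le B$, where $B\geq220$ is fixed so that the short valid relations generate all valid ones. An element or cocharacter of $T^+$ is \emph{generic} if every short relation that it satisfies is valid. The genericity of $c_w(\pi)$ is equivalent to $h_w(\pi)\neq0$ for a certain nonzero $h_w\in\cH_w$.

\begin{lem}\label{lem:rigid}
A map $\beta:\Omega\to\Omega$ which takes short valid relations to valid relations, and satisfies $\sum\beta(\omega)=0$, is given by an element of $W$.
\end{lem}

\begin{proof}
By the first condition $\beta$ extends to an affine map of $\R^7$, and by the second this map is linear. The $28$ pairs $\pm\omega$ have inner products $3/2$ with themselves and $\pm1/2$ with one another. So the Gram matrix of the tensors $\omega\otimes\omega$ is nonsingular, and they form a basis of $\Sym^2\R^7$. The quadratic form $|\beta x|^2-|x|^2$ vanishes on $\Omega$, hence identically. Thus $\beta$ is an isometry of the weight lattice, and these form the group $W$.
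\end{proof}

There are finitely many Galois extensions of $F$ of degree at most $56!$ which are unramified outside $S$. Choose a finite set $Q_0$ of places outside $S$ whose Frobenius elements meet every conjugacy class in the Galois group of their compositum.

\begin{prop}\label{prop:group}
Let $U$ be a semisimple $\ell$-adic representation of $\Gal(\bar F/F)$, unramified outside $S$, and let $I$ be the Zariski closure of its image. Let $c_w\in q_w^{27/2}\hat T$ be given for $w\notin S$. Assume that
\begin{enumerate}
\item each eigenvalue of $\Frob_w$ on $U$ is of the form $\omega(c_w)$ with $\omega\in\Omega$;
\item some cocharacter of $I$ has among its weights on $U$ the $56$ weights on $V$ of a generic cocharacter $\nu$ of $T^+$;
\item $c_w$ is generic for $w\in Q_0$.
\end{enumerate}
Then there is $\rho:\Gal(\bar F/F)\to\hat G^+(\Ql)$, unramified outside $S$, such that $\rho(\Frob_w)\sim c_w$ whenever $c_w$ is generic. Moreover $\rho(\Frob_w)$ and $c_w$ have the same characteristic polynomial on $V$ for a set of places of density one.
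\end{prop}

\begin{proof}
By (1), every element of $I$ has at most $56$ distinct eigenvalues. Let $T$ be a maximal torus containing the cocharacter in (2). It has exactly $56$ weight spaces, and we label them by $\Omega$ using $\nu$. Let $Z$ be the centralizer of $T$ in $I$. An element $z\in Z$ is semisimple, and it acts by a scalar on each weight space, since otherwise a general element of $zT$ would have too many eigenvalues. So $Z\subset\Gm^\Omega$, and our cocharacter is identified with $\nu$. The normalizer of $T$ permutes $\Omega$ with kernel $Z$.

The subgroup $I^\circ Z$ is normal in $I$, of index at most $56!$. Suppose it is proper. Then it misses $\Frob_w$ for some $w\in Q_0$. After conjugation, the semisimple part of $\Frob_w$ normalizes $T$ and has a cycle of length $m\ge2$ on $\Omega$. Two of its eigenvalues then differ by a primitive $m$-th root of unity, contradicting (1) and (3). So $I=I^\circ Z$.

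Each element of $Z$ acts on $I^\circ$ like an element of $T$. Therefore $Z=TC$ and $I=I^\circ C$, where $C$ is the centre of $I$. In particular every semisimple element of $I$ is conjugate into $Z$.

The elements with $56$ distinct eigenvalues are open and dense in $I$, so they include $\Frob_w$ for a set of places of density one. The conjugates in $Z$ of the semisimple parts of these Frobenius elements are Zariski dense in $Z$. By (1), each lies in $\beta T^+$ for some permutation $\beta$ of $\Omega$. Thus each component of $Z$ lies in some $\beta T^+$, and then $T\subset\beta T^+$. Since $\nu$ is generic, Lemma~\ref{lem:rigid} gives $\beta\in W$. Hence $Z\subset T^+$. For the same reason, the Weyl group of $I^\circ$ acts on $\Omega$ through $W$.

Let $\alpha$ be a root of $I^\circ$, with reflection $s_\alpha\in W$. On $T$ we have
$$
\omega-s_\alpha\omega=k_\omega\alpha,\qquad k_\omega=\langle\omega,\alpha^\vee\rangle,\qquad|k_\omega|\le55.
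$$
The relations $k_{\omega'}(\omega-s_\alpha\omega)=k_\omega(\omega'-s_\alpha\omega')$ are short and hold on $\nu$, so they are valid. Thus $s_\alpha$ is the reflection in a root $a$ of $\hat G$. Since $a$ is a difference $\omega-s_\alpha\omega$, we can choose its sign so that $a|_T=j\alpha$ with $1\le j\le55$.

The root vector of $\alpha$ maps some weight space $\omega'$ nontrivially to another one $\omega$. The short relation $a=j(\omega-\omega')$ holds on $\nu$ and is therefore valid. A root is primitive in the root lattice, so $j=1$. It follows that $\alpha^\vee=a^\vee$, and that $a=\omega-\omega'$ is trivial on $C$.

The roots $a$ obtained in this way are stable under their own reflections. As $\Esev$ is simply laced, they form a closed subsystem. Their root groups, together with $T$, generate a reductive subgroup of $\hat G^+$ which commutes with $C$ and has the root datum of $I^\circ$. The inclusion $Z\subset T^+$ therefore extends to a homomorphism $I=I^\circ C\to\hat G^+$. This defines $\rho$.

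Let $w\notin S$, and let $t\in Z$ be conjugate to the semisimple part of $\Frob_w$. By (1) there is a map $\beta:\Omega\to\Omega$ with $\omega(t)=\beta(\omega)(c_w)$. For a set of places of density one, $\beta$ is bijective and the characteristic polynomials agree. So $\det r\rho$ is a power of the cyclotomic character, and $\det r(t)=\det r(c_w)$ for all $w\notin S$. If $c_w$ is generic, this equality gives $\sum\beta(\omega)=0$, and $\beta$ takes short valid relations to valid ones. By Lemma~\ref{lem:rigid}, $t\sim c_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E7}]
Choose $K^\ell$, hyperspecial outside $S$, fixing a vector of the given representation. For a weight $\lambda$ with component $\lambda_1$ at $\infty_1$, let $\nu$ be the cocharacter of $T^+$ with weights
\begin{equation}\label{eq:HT}
\tfrac{27}{2}+\langle\omega,\lambda_1+\delta\rangle,\qquad\omega\in\Omega.
\end{equation}
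Choose $Y$ so that $\nu$ is generic for $\lambda\notin Y$, and put $h=\prod_{w\in Q_0}h_w$.

Let $\pi\in\Pi(Y,h)$, and let $\mathbb V$ be the coefficient system of its weight. Take $K$ small at $S$ and hyperspecial elsewhere. Let $U$ be the semisimplification of the generalized eigenspace in $H^{27}(\Sh_{K,\bar F},\mathbb V)$ for the spherical eigenvalues of $\pi$. It satisfies hypothesis (1) of Proposition~\ref{prop:group} by Theorem~\ref{thm:ES}, and (3) holds by the choice of $h$.

By Corollary~\ref{cor:JL}, every member of the discrete series packet contributes cuspidal classes to this eigenspace. So all the numbers \eqref{eq:HT} are jumps of its Hodge filtration (see \cite{Har}). The Hecke-equivariant de Rham comparison theorem holds for all Shimura varieties \cite{DLLZ,LLZ}. These numbers are therefore Hodge--Tate weights of $U$ for the embedding $F\to\Ql$ given by $\infty_1$. The Hodge--Tate cocharacter takes values in $I$, which gives (2).

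Now apply Proposition~\ref{prop:group}, and then Proposition~\ref{prop:interp}.
\end{proof}

\section{Groups of type $\Esix$}\label{sec:E6}

Let $H$ and $E$ be as in Theorem~\ref{thm:main}. The words split and inert refer to $E/F$. At a split place $w$, the chosen embedding $\bar F\to\bar F_w$ singles out a place of $E$, also denoted $w$.

\subsection{The endoscopic group}

Put $\bar G=\hat G/\{\pm1\}$; it acts on $\Sym^2V$. Fix $\omega_0\in\Omega$, and let $L_\pm\subset V$ be the lines of weight $\pm\omega_0$. Their common stabilizer in $\bar G$ is a Levi subgroup $M$ with derived group $\hat H$. Its centre is the image of a minuscule cocharacter $\zeta$. Under $\hat H$ we have
$$
V=L_+\oplus V_{27}\oplus V_{27}^*\oplus L_-,
$$
and a lift of $\zeta(a^2)$ acts on the summands by $a^3,a,a^{-1},a^{-3}$. The character $d=2\omega_0$ of $M$ has kernel $\hat H$, and $d(\zeta(a))=a^3$.

The group $\bar G$ contains $\mathsf F_4\times\PGL_2$, with $\mathsf F_4\subset\hat H$ and with $\zeta(\Gm)$ a maximal torus of $\PGL_2$. Let $n\in\PGL_2$ be an involution inverting $\zeta$. It exchanges $L_+$ and $L_-$, and acts on $\hat H$ by the pinned outer automorphism. We identify
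$$
{}^LH=\hat H\rtimes\langle n\rangle\subset M\rtimes\langle n\rangle.
$$
The group on the right is the stabilizer of the pair $\{L_+,L_-\}$. It is also the centralizer of $s=\zeta(-1)$.

Choose a definite quaternion algebra over $F$ containing $E$. Together with the definite form of $\mathsf F_4$, it defines through $\mathsf F_4\times\PGL_2$ a definite adjoint group $G$ of type $\Esev$ (Tits' construction). Let $G_1$ be its simply connected cover. The norm one torus $U$ of $E/F$ embeds in $G_1$. Its centralizer $H_1$ has centre $U$, and carries a character $\det:H_1\to U$ which is $z\mapsto z^3$ on the centre.

The quotient $H_0=H_1/U$ is a definite inner form of $H$. It is quasi-split at every finite place, because $\mathsf F_4$ splits there. The map $H_1\to H_0$ is surjective on rational and adelic points, since the obstruction is killed by both $2$ and $3$. The $L$-group of $H_1$ is $M\rtimes\langle n\rangle$, and with $s$ it defines an elliptic endoscopic datum $\mathfrak e$ for $G_1$.

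Enlarge $S$ so that it contains the set $S_0$ for $G$, and so that $E$, $H$, $H_0$ and $G$ are unramified outside $S$. Let $S'$ be the set of finite places of $S$ other than $v$. Enlarging $S$ again, we may assume that
\begin{equation}\label{eq:S}
\text{a quadratic character of $\A_F^\times/F^\times$, unramified outside $S$ and trivial at $S'$, is trivial.}
\end{equation}

\subsection{Twisting by a character}

Let $\pi$ be an automorphic representation of $H$ which is spherical outside $S$. The eigenvalues of $c_w(\pi)$ on $V_{27}$, for split $w\notin S$, are algebraic numbers. There is a constant $C>0$, independent of $w$, such that each of them satisfies $|\ord_p|\le C$. Here $p$ is the prime below $w$, and $\ord_p$ is any valuation of $\overline\Q$ with $\ord_p(p)=1$.

Indeed, a Hecke operator of fixed type preserves a $p$-adic lattice of algebraic modular forms after multiplication by a power of $p$ depending only on the weight. The Satake isomorphism introduces only bounded powers of $q_w$. This bounds the valuations from below, and their sum is zero.

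Let $\eta$ be a character of $U(\A_F)/U(F)$, unramified outside $S$. Then $\varphi(a)=\eta(a/\bar a)$ is an algebraic Hecke character of $E$, whose infinity type $(k_\tau)$ satisfies $k_{\bar\tau}=-k_\tau$. We also write $\varphi$ for its $\ell$-adic avatar. Twisting by $\eta\circ\det$ turns $c_w(\pi)$ into
$$
c_w(\pi,\eta)=\begin{cases}\zeta(\varphi(w))\,c_w(\pi)&\text{if $w$ is split,}\\ c_w(\pi)&\text{if $w$ is inert.}\end{cases}
$$
We call $\eta$ \emph{large} if $|\sum_{\tau\in\Sigma}k_\tau|>2C$ for every nonempty set $\Sigma$ of embeddings of $E$ containing no conjugate pair.

\begin{lem}\label{lem:split}
Let $\eta$ be large and let $w\notin S$ be split.
\begin{enumerate}
\item For a suitable $\ord_p$, the eigenvalues $\varphi(w)^{\pm3}$ of $c_w(\pi,\eta)$ on $\Sym^2L_\pm$ have the two extreme valuations among its eigenvalues on $\Sym^2V$, and each extreme occurs once.
\item If $c\in M$ is conjugate to $c_w(\pi,\eta)$ in $\bar G$ and $d(c)=\varphi(w)^3$, then the two are conjugate in $M$.
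\end{enumerate}
\end{lem}

\begin{proof}
We can choose the valuation so that $\ord_p\varphi(w)=\pm\sum_{\tau\in\Sigma}k_\tau$ for a set $\Sigma$ as above. This gives (1). For (2), conjugate both elements into the maximal torus of $M$. By (1), an element of $W$ carrying one to the other fixes $\omega_0$. It therefore lies in the Weyl group of $M$.
\end{proof}

\subsection{Construction of the transfer}

\begin{prop}\label{prop:transfer}
Let $\pi$ be an automorphic representation of $H$ of regular weight, spherical outside $S$ and Steinberg at $v$. There are a large character $\eta$ and an automorphic representation $\pi_G$ of $G$, both unramified outside $S$, such that the image of $c_w(\pi_G)$ in $\bar G$ is conjugate to $c_w(\pi,\eta)$ for all $w\notin S$.
\end{prop}

We first recall the properties of the transfer factors $\Delta_u$ for $G_1$ that we need (see \cite{LS1} and \cite[I.2]{MW}). We write $f^H_u$ for a transfer to $\mathfrak e$.

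\begin{itemize}
\item[(T1)] Each endoscopic datum $\mathfrak e'$ determines a quadratic character $\chi_{\mathfrak e'}$ of $\A_F^\times/F^\times$, given by the Galois action on a lift to $\hat G$ of its semisimple element. View it as a character of $G(\A_F)$ through $H^1(\cdot,\mu_2)$. Conjugating $f_u$ by $g\in G(F_u)$ multiplies its transfer to $\mathfrak e'$ by $\chi_{\mathfrak e'}(g)$. The character $\chi_{\mathfrak e}$ is that of $E/F$.
\item[(T2)] Multiplying both arguments of $\Delta_u$ by $-1$ multiplies it by a sign $\epsilon_u$. We have $\epsilon_u=1$ for $u\notin S$, and $\prod\epsilon_u=1$.
\item[(T3)] The element $n$ defines an outer automorphism $\theta$ of $\mathfrak e$. We have $\Delta_u(\theta\gamma',\gamma)=e_u(\gamma')\Delta_u(\gamma',\gamma)$, where $e_u$ is a multiple of a character and $\prod e_u=1$ on rational points. We let $\theta$ act on stable orbital integrals with the factor $e_u$. Then all transfers are $\theta$-invariant, and so is $ST_e$.
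\item[(T4)] Let $u$ be finite and let $z\in U(F_u)$ have centralizer $H_1$ in $G_1$. Then $\Delta_u(\gamma,\gamma)$ is constant for regular $\gamma\in H_1(F_u)$ near $z$ \cite[Theorem 1.6.A]{LS2}.
\item[(T5)] Let $u$ be real and let $f_u$ be a class function. Viewed on the compact group $H_1(F_u)$, its transfer is a nonzero multiple of $\det^j\prod_\alpha(1-\alpha^{-1})f_u$. Here $j$ is a fixed integer and $\alpha$ runs over the $27$ positive roots outside $H_1$ \cite[\S7]{Ko3}.
\item[(T6)] Let $u$ be finite. Transfer is a bijection from the orbital integrals of cuspidal functions on $G_1(F_u)$ onto the families of stable orbital integrals of cuspidal functions on its elliptic endoscopic groups which are invariant under the automorphisms of the data \cite[Proposition 3.5]{Ar2}.
\end{itemize}

We also use Harish-Chandra descent in the following form. Let $\cO\subset H_1(F_u)$ be open, closed and invariant under stable conjugacy. Suppose that $1-\operatorname{Ad}\gamma$ is invertible on $\Lie G_1/\Lie H_1$ for $\gamma\in\cO$, and that any element of $G_1(\bar F_u)$ conjugating one point of $\cO$ to another lies in $H_1$. Then $G_1(F_u)\times^{H_1(F_u)}\cO\to G_1(F_u)$ is an open embedding. So every test function on $\cO$ has a \emph{lift} to $G_1(F_u)$, with the same orbital integrals on $\cO$ and zero orbital integrals at classes not meeting $\cO$.

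\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
By Theorem~\ref{thm:stf} and the argument of Corollary~\ref{cor:JL}, we may replace $\pi$ by a representation of $H_0$ with the same weight and the same parameters outside $S$, still Steinberg at $v$.

Let $\mathcal X$ be the set of automorphic representations $\pi'$ of $H_0$ which are spherical outside $S$, agree with $\pi$ at $v$, at infinity and at the split places outside $S$, and have $c_w(\pi')$ conjugate to $c_w(\pi)$ in $\bar G$ at the inert places outside $S$. For a test function $g$ on $H_1(F_{S'})$, put
$$
\Theta(g)=\sum_{\pi'\in\mathcal X}m(\pi')\tr\pi'_{S'}(g).
$$
This is a finite sum.

\emph{Step 1: the places of $S'$.} For $u\in S'$, choose $z_u\in U(F_u)$ such that the eight elements $\pm z_u^{\pm1}$, $\pm z_u^{\pm3}$ are distinct. Let $K'_u\subset H_1(F_u)$ be a small compact open subgroup. Lift the characteristic function of $z_uK'_u$ to $G_1(F_u)$, and add its translate by $-1$. Average the result against $\chi_{\mathfrak e}$ under conjugation by representatives of $G(F_u)$ modulo the image of $G_1(F_u)$. Call the resulting even function $f_u$. By (T1), its transfer to $\mathfrak e'$ vanishes unless $\chi_{\mathfrak e'}=\chi_{\mathfrak e}$ at $u$.

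The transfer $f_u^H$ is supported near the finitely many semisimple classes of $H_1$ which are conjugate in $G_1$ to $\pm z_u$. Among these only $z_u$ has determinant $z_u^3$. By (T2) and (T4), we can choose $f^H_u$ to transform under $-1$ by $\epsilon_u$, and to be a nonzero multiple of the characteristic function of $z_uK'_u$ on the set where $\det$ is near $z_u^3$.

The distribution $\Theta$ is positive on the characteristic function of $\prod z_uK'_u$, since $\pi\in\mathcal X$ and the central characters are trivial. By Fourier inversion in the variable $\det$, we have
\begin{equation}\label{eq:nonzero}
\Theta\bigl(f^H_{S'}\cdot\eta_{S'}\circ\det\bigr)\neq0
\end{equation}
for a nonempty open set of characters $\eta_{S'}$ of $U(F_{S'})$. All of them satisfy $\eta_u(-1)=\epsilon_u$.

\emph{Step 2: the character.} Choose places $w_1,\dots,w_m$ of $E$, of degree one over $\Q$ and not above $S$, whose Frobenius elements topologically generate the Galois group of the maximal abelian extension of $E$ unramified outside $S$. Let $\mathcal B$ be the set of algebraic Hecke characters $\beta$ of $E$, unramified outside $S$, such that each $\beta(w_i)$ is either $1$ or an eigenvalue of $c_{w_i}(\pi)^{\pm2}$ on $V_{27}$. This set is finite.

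Choose a character $\eta_v$ of the maximal compact subgroup $U_v^c$ of $U(F_v)$ with $\eta_v(-1)=\epsilon_v$. Take it so ramified that the resulting $\varphi^2$, $\varphi^4$ and $\varphi^6$ differ from every $\beta\in\mathcal B$ on the units of $E\otimes F_v$.

The group
$$
U(F_{S'})\times U_v^c\times\mu_2(F\otimes\R)\times\prod_{w\notin S}U(\cO_w)
$$
meets $U(F)$ in $\{\pm1\}$. By duality, any character of it which is trivial on $-1$ is a limit of restrictions of automorphic characters. Since $\prod\epsilon_u=1$, there is an automorphic $\eta$, unramified outside $S$, which satisfies \eqref{eq:nonzero}, extends $\eta_v$, and has $\eta_u(-1)=\epsilon_u$ for all $u$.

If $\eta'$ is any automorphic character unramified outside $S$, these properties hold for $\eta\eta'^j$ for infinitely many $j$. Taking $\eta'$ with all the sums $\sum_{\tau\in\Sigma}k_\tau$ nonzero, we can make $\eta$ large, with all $|k_\tau|$ as big as we like.

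\emph{Step 3: the real places and $v$.} Let $u$ be real. By (T5) and Weyl's formula, the transfer of an irreducible character of $G_1(F_u)$ is a multiple of a signed sum of $56$ irreducible characters of $H_1(F_u)$. Since $|k_\tau|$ is big, we can choose this character $f_u$ so that one term is the conjugate of the character of $\pi_u\otimes\eta_u\circ\det$, and the other $55$ have different central characters. The function $f_u$ is even because $\eta_u(-1)=\epsilon_u$.

At $v$, let $f'$ be the pullback of $\EP$ to $H_1(F_v)$, multiplied by $\eta_v^{-1}\circ\det$. If $v$ is split, we also restrict it to the set where $\ord\det\in\{1,2,3\}$. We claim that there is an even $f_v$ with
$$
f_v^H=f'+\theta f',
$$
whose transfer vanishes for every datum whose semisimple element is not conjugate into $\zeta(\Gm)$. If $v$ is not split, this follows from (T6).

If $v$ is split, $H_1$ is a Levi subgroup over $F_v$. The support of $f'$ lies in the set $\cO$ of elements which are compact modulo the centre and have $\ord\det\in\{1,2,3\}$. These elements strictly contract the unipotent radical, so descent applies. On $\cO$ the transfer factor depends only on $\ord\det$; divide $f'$ by it and lift. The orbital integrals of the lift vanish except on elliptic tori $T$ of $H_1$, where they are constant on stable classes. So its $\kappa$-orbital integrals vanish unless $\kappa$ is trivial on $H^1(F_v,T)$, that is, unless $\kappa\in\zeta(\Gm)$.

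In both cases, passing to the even part does not change $f_v^H$, since $\eta_v(-1)=\epsilon_v$.

\emph{Step 4: the trace identity.} Let $f=f_Sf^S$, with $f^S$ spherical. Since $G_1$ is anisotropic, \cite[Theorem 9.6]{Ko1} expresses the trace of $f$ on $L^2(G_1(F)\backslash G_1(\A_F))$ as a sum of stable terms indexed by the elliptic endoscopic data $\mathfrak e'$.

Suppose that $\mathfrak e'$ contributes. By (T1), $\chi_{\mathfrak e'}$ is unramified outside $S$. By Step 1 and \eqref{eq:S}, it equals $\chi_{\mathfrak e}$. By Step 3 its semisimple element may be taken to be some $\zeta(a)$. This element has a disconnected centralizer, because $\chi_{\mathfrak e'}\neq1$, and so $a=-1$. A datum with semisimple element $s$ is determined by its quadratic character. Hence $\mathfrak e'=\mathfrak e$.

The term of $\mathfrak e$ in Kottwitz's formula omits the classes that are not $(G_1,H_1)$-regular. These contribute zero by (T5), so the term is a nonzero multiple of $ST_e(f^H)$. By (T3), $f'$ and $\theta f'$ contribute equally to it. Theorem~\ref{thm:stf} now gives a constant $c\ne0$ such that
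\begin{equation}\label{eq:identity}
\tr\bigl(f\mid L^2(G_1)\bigr)=c\,\tr\bigl(f'\otimes(f^v)^H\mid L^2(H_1)\bigr)
\end{equation}
for all $f^S$. By the fundamental lemma, both sides are finite linear combinations of characters of the spherical Hecke algebra of $G_1$.

\emph{Step 5: there is no cancellation.} Let $\sigma$ be an automorphic representation of $H_1$ which contributes to the right side of \eqref{eq:identity}, and whose parameters are conjugate in $\bar G$ to the $c_w(\pi,\eta)$. Its central character gives an algebraic Hecke character $\Psi$ of $E$, with $\Psi(w)=d(c_w(\sigma))$ at split places. By the choice of $f'$, we have $\Psi=\varphi^3$ on the units at $v$.

Each $\Psi(w_i)$ is the value of some $2\omega$ at $c_{w_i}(\pi,\eta)$. So there is $j_i\in\{\pm1,\pm3\}$ such that $(\Psi\varphi^{-j_i})(w_i)$ is $1$ if $j_i=\pm3$, and is an eigenvalue of $c_{w_i}(\pi)^{\pm2}$ on $V_{27}$ otherwise. As $w_i$ has degree one, the valuations of this number are, up to sign, the entries of the infinity type of $\Psi\varphi^{-j_i}$. These entries are therefore bounded by $2C$.

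Since $\eta$ is large, all the $j_i$ have a common value $j$, and $\Psi\varphi^{-j}\in\mathcal B$. Restricting to the units at $v$ shows that $j=3$. Then $\Psi\varphi^{-3}$ is trivial at every $w_i$, so $\Psi=\varphi^3$.

Thus $\sigma=\pi'\otimes\eta\circ\det$ for a representation $\pi'$ of $H_0$. By Step 3 and Lemma~\ref{lem:split}(2), $\pi'\in\mathcal X$. The total coefficient of the system $(c_w(\pi,\eta))_w$ in \eqref{eq:identity} is therefore a nonzero multiple of \eqref{eq:nonzero}. So this system occurs in an automorphic representation of $G_1$. Its central character is trivial, because every $f_u$ is even.

\emph{Step 6: passage to $G$.} The map
$$
G_1(F)\mu_2(\A_F)\backslash G_1(\A_F)/G_1(\hat\cO^S)\to G(F)\backslash G(\A_F)/G(\hat\cO^S)
$$
is injective. Indeed, an element of $G(F)$ identifying two points has a class in $F^\times/F^{\times2}$ which is a unit outside $S$ and a square at $S$, and so is trivial by \eqref{eq:S}. Both spaces are compact, so restriction of automorphic forms along this map is surjective. It commutes with the spherical Hecke algebra of $G_1$. Our system of eigenvalues therefore extends to one occurring on $G$.
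\end{proof}

\subsection{Compatibilities}

\subsubsection{Inert places}

Call a semisimple element $c\in\hat Hn$ \emph{generic} if $1$ is an eigenvalue of $c^4$ on $V_{27}$ with multiplicity exactly $3$. At an inert place, the genericity of $c_w(\pi)$ is the nonvanishing of a nonzero element $h_w\in\cH_w$.

\begin{lem}\label{lem:inert}
Let $c,c'\in\hat Hn$ be semisimple and conjugate in $\bar G$. If $c$ is generic, they are conjugate under $\hat H$.
\end{lem}

\begin{proof}
Let $A$ be a maximal torus of $\mathsf F_4$. We may assume that $c=tn$ with $t\in A$. Exactly three weights of $V_{27}$ are trivial on $A$, their sum is zero, and no root of $\hat H$ is trivial on $A$. It follows that the centralizer $Z$ of $A$ in $\bar G$ is a Levi subgroup of type $\mathsf A_1^3$, and that $V^A$ is the tensor product of the three standard representations.

The lines of $\bar G\cdot L_+$ contained in $V^A$ are the pure tensors. This holds because each component of the fixed locus of $A$ in this flag variety is the $Z$-orbit of a weight line. So these lines form a copy of $(\mathbb P^1)^3$. The element $c$ lies in $Z$, has square in $A$, and exchanges $L_+$ and $L_-$. It therefore acts by a nontrivial involution on each $\mathbb P^1$.

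Write $c=gc'g^{-1}$ and put $L=gL_+$. As $c'^2\in\hat H$ acts trivially on $L_+$, the element $t^2$ acts on $L$ by $\pm1$. Genericity gives $L\subset V^A$. The symplectic form of $V$ pairs $L$ nontrivially with $cL=gL_-$. Hence no coordinate of $L$ in $(\mathbb P^1)^3$ is fixed by $c$, and the same holds for $L_+$.

A maximal torus of $Z$ containing $c$ acts transitively on the points with this property. Modifying $g$ by an element of this torus, we may assume that $gL_+=L_+$. Then $gL_-=cL_+=L_-$, so $g\in M$.

Write $g=g_0\zeta(a)$ with $g_0\in\hat H$. Then $c=g_0\zeta(a^2)c'g_0^{-1}$, so $\zeta(a^2)\in\hat H$ and $a^6=1$. Since $\zeta(\mu_3)\subset\hat H$ and $\zeta(-1)$ commutes with $c'$, we can take $g\in\hat H$.
\end{proof}

\subsubsection{Descent to the $L$-group}

\begin{prop}\label{prop:descent}
Let $\pi$ be as in Proposition~\ref{prop:transfer}. There is $\rho_\pi:\Gal(\bar F/F)\to{}^LH(\Ql)$, unramified outside $S$, such that $\rho_\pi(\Frob_w)\sim c_w(\pi)$ for all split $w\notin S$, and for all inert $w\notin S$ at which $c_w(\pi)$ is generic.
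\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:E7} to $\pi_G$ and project to $\bar G$. We obtain $\bar\rho:\Gal(\bar F/F)\to\bar G(\Ql)$, whose Frobenius classes outside $S$ are the $c_w(\pi,\eta)$. The Zariski closure $I$ of the image of $\Gal(\bar F/E)$ under $(\bar\rho,\varphi)$ is reductive. The split places have density one in $E$, so $\varphi(x)^3$ is an eigenvalue on $\Sym^2V$ of every $x\in I$.

Fix a split place $w_0\notin S$. Conjugate $\bar\rho$ so that the semisimple part of $\bar\rho(\Frob_{w_0})$ is $c_{w_0}(\pi,\eta)$. A power of the corresponding element of $I$ lies in a maximal torus $T$. Evaluating characters of $T$ at this element and taking valuations defines a linear form on $X^*(T)$. By Lemma~\ref{lem:split}(1), its extreme values on the weights of $\Sym^2V$ are attained only on the lines $\Sym^2L_\pm$. The characters $\varphi^{\pm3}$ are weights of $T$ with these extreme values, so they are the weights of these lines.

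Let $\alpha$ be a root of $I^\circ$. The weight $\varphi^3$ is fixed by the Weyl group of $I^\circ$. If $\varphi^3\alpha$ were a weight, then $\varphi^3\alpha^{-1}$ would be one too, contradicting extremality. So $I^\circ$ stabilizes $\Sym^2L_+$, and likewise $\Sym^2L_-$.

Thus $\Sym^2L_\pm$ is exactly the set of vectors on which some open subgroup of the Galois group acts by $\varphi^{\pm3}$. Let $c$ be a complex conjugation; it satisfies $\varphi(cgc)=\varphi(g)^{-1}$. It follows that $\Gal(\bar F/E)$ preserves $L_+$ and $L_-$, and that $c$ exchanges them. So $\bar\rho$ takes values in $M\rtimes\langle n\rangle$, compatibly with the maps to $\Gal(E/F)$.

The character $(d\circ\bar\rho)\varphi^{-3}$ of $\Gal(\bar F/E)$ has finite order. At each split $w\notin S$, the eigenvalue $d(\bar\rho(\Frob_w))$ therefore has the same valuations as $\varphi(w)^3$. By Lemma~\ref{lem:split}(1) the two are equal. Hence $d\circ\bar\rho=\varphi^3$.

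After conjugating by an element of $\zeta(\Gm)$, we have $\bar\rho(c)\in\hat Hn$. Put
$$
\rho_\pi(c)=\bar\rho(c),\qquad\rho_\pi(g)=\zeta(\varphi(g))^{-1}\bar\rho(g)\quad\text{for }g\in\Gal(\bar F/E).
$$
Since $\bar\rho(c)$ inverts $\zeta$, this defines a homomorphism to $\hat H\rtimes\langle n\rangle$, unramified outside $S$.

At a split place, Lemma~\ref{lem:split}(2) gives $\rho_\pi(\Frob_w)\sim c_w(\pi)$. At an inert place, $\rho_\pi(\Frob_w)$ and $\bar\rho(\Frob_w)$ lie in $Mn$ and differ by an element of $\zeta(\Gm)$, so they are conjugate under $\zeta(\Gm)$. We conclude by Lemma~\ref{lem:inert}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $S$ as above, containing the ramified places of the given representation, and choose $K^\ell$ fixing a nonzero vector in it. Let $Y$ be the union of the walls. Put $h_w=1$ at split places, and let $h_w$ define genericity at inert places.

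By Proposition~\ref{prop:descent}, every $\pi\in\Pi(Y,1)$ satisfies condition (2) of Proposition~\ref{prop:interp}. Condition (1) holds at the split places for the same reason, and at the inert places because both traces vanish. Proposition~\ref{prop:interp} gives the theorem.
\end{proof}

\subsection{Forms (mod $\ell$)}

An algebraic modular form (mod $\ell$) is a $J$-equivariant function on $X$ with values in a finite-dimensional smooth $\overline{\mathbb F}_\ell$-representation of a compact open subgroup $J\subset\mathcal G$.

\begin{cor}\label{cor:modl}
Consider a system of Hecke eigenvalues occurring in algebraic modular forms (mod $\ell$) on a definite adjoint group $H$ of type $\Esix$. There is a continuous homomorphism $\bar\rho:\Gal(\bar F/F)\to{}^LH(\overline{\mathbb F}_\ell)$, compatible with the maps to $\Gal(E/F)$, such that for almost all $w$ the $\hat H$-invariant functions take the same values at $\bar\rho(\Frob_w)$ as at the Satake parameter of the system.
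\end{cor}

\begin{proof}
After shrinking $J$, the system occurs in the $\overline{\mathbb F}_\ell$-valued functions on the finite set $X/J$. By the Deligne--Serre lemma it is the reduction of the system of an automorphic representation $\pi$.

The homomorphism attached to $\pi$ is defined over a finite extension of $\Q_\ell$ and has compact image. It therefore fixes a rational point of the building of $\hat H$. Over a further finite extension, this point is $\hat H$-conjugate to the standard hyperspecial vertex. So a conjugate of the homomorphism takes values in ${}^LH(\overline{\Z}_\ell)$, and we reduce it modulo the maximal ideal.
\end{proof}

\end{document}
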